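\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\def\i{^{-1}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\<{\langle}
\def\>{\rangle}
\def\D{\Delta}
\def\d{\delta}
\def\s{\sigma}
\def\l{\lambda}
\def\ZZ{\mathbb Z}
\def\NN{\mathbb N}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\cc{\mathcal C}
\def\cj{\mathcal J}
\def\co{\mathcal O}
\def\tW{\tilde W}
\def\tH{\tilde H}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{Fundamental elements and tempered characters of affine Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fundamental elements of an affine Weyl group represent the $\s$-conjugacy classes of a loop group. We use them to define a standard basis of the cocenter of an affine Hecke algebra, and we show that the Kazhdan-Lusztig recursion, run over Newton points, turns it into a canonical basis. Our main theorem says that on this basis the tempered characters are independent of the parameter. This expresses them explicitly through characters of the affine Weyl group, for every root datum and every positive weight function. As an application, we compute the character of a discrete series from its elliptic values. For equal parameters we relate the canonical basis to Lusztig's asymptotic algebra.
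\end{abstract}
\maketitle

\section{Introduction}
An element $x$ of the Iwahori-Weyl group of a loop group is {\it fundamental} if its Iwahori double coset is one orbit for $\s$-conjugation by the Iwahori subgroup \cite{GHKR}. Nie \cite{N} proved that these are exactly the straight elements. For a split group this means that $\ell(x^n)=n\ell(x)$ for all $n \ge 1$. Fundamental elements represent the $\s$-conjugacy classes, much as Weyl group elements represent the Schubert cells. Kazhdan and Lusztig \cite{KL1} found that the bar involution, which records how Schubert cells fit together, governs the characters of simple highest weight modules. In this paper we apply their recursion to fundamental elements, and we prove that it computes the tempered characters of affine Hecke algebras.

\

Let $\tW=X \rtimes W$ be the extended affine Weyl group of a reduced root datum and $S^a$ its set of simple reflections. Let $L: S^a \to \ZZ_{>0}$ take equal values on $\tW$-conjugate reflections. Let $H$ be the Hecke algebra over $A=\CC[v,v\i]$, with basis $T_w$ and quadratic relations $(T_s-v^{L(s)})(T_s+v^{-L(s)})=0$. Its specialization at $v=c>0$ is denoted by $H_c$, so that $H_1=\CC[\tW]$. The bar involution is the $\CC$-linear ring automorphism with $\bar v=v\i$ and $\overline{T_w}=T_{w\i}\i$. It acts on the {\it cocenter} $\cc=H/[H,H]$. Let $R \subset \CC(v)$ be the ring of functions with no pole on $\RR_{>0}$, and put $\cc_R=R \otimes_A \cc$.

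For conjugacy classes $\co', \co$ of $\tW$, we write $\co' \prec \co$ if their Kottwitz points agree and the Newton point of $\co'$ is strictly smaller than that of $\co$. Let $d(\co)$ be the dimension of the subspace of $X \otimes \RR$ fixed by the linear part of an element of $\co$.

Every class $\co$ contains a product $ux$, where $x$ is fundamental and $u$ lies in a finite standard parabolic subgroup $W_J$ normalized by $x$. The Hecke algebra of $W_J$ contains an element $h_u$ whose twisted character values are those of $u$ in the group. In \S\ref{standard} we show that the class $E_\co$ of $h_uT_x$ in $\cc_R$ depends only on $\co$, and that the $E_\co$ form a basis.

\begin{thm}\label{basis}
For each conjugacy class $\co$ there is a unique $C_\co \in \cc_R$ such that
$$\overline{C_\co}=C_\co, \qquad C_\co=E_\co+\sum_{\co' \prec \co} p_{\co',\co}\,E_{\co'}, \qquad p_{\co',\co} \in v\i\CC[v\i].$$
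Moreover, $p_{\co',\co}=0$ unless $d(\co')<d(\co)$.
\end{thm}

The $p_{\co',\co}$ are found by a finite recursion. Its input consists of the $R$-polynomials of $\tW$, the character tables of finite Hecke algebras, and the class polynomials of \cite{HN}. For equal parameters, the class polynomials are the ones which control affine Deligne-Lusztig varieties \cite[Theorem 6.1]{H}. In type $A$, a basis of a similar kind was constructed geometrically by Schiffmann \cite{Sc} for the elliptic Hall algebra.

\

Fix $c>1$. By work of Opdam \cite{O} and Solleveld \cite{So}, a simple tempered $H_c$-module deforms to $H_v$-modules $\pi_v$, and hence has a limit $\pi_1$, which is a representation of $\tW$. Solleveld proved that $\pi_c \mapsto \pi_1$ is an isomorphism of rational Grothendieck groups; see Theorem \ref{deform}. The deformation is defined analytically. Our main result is a combinatorial formula for the inverse isomorphism. We write $C_\co(c)$ for the specialization of $C_\co$ at $v=c$.

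\begin{thm}\label{main}
(a) For every simple tempered $H_c$-module $\pi_c$ and every class $\co$,
$$\tr(C_\co(c),\pi_c)=\tr(C_\co(1),\pi_1).$$

(b) For a finite-dimensional unitary representation $\varrho$ of $\tW$, define a trace on $H_c$ by $C_\co(c) \mapsto \tr(C_\co(1),\varrho)$. These traces span the same space as the tempered characters of $H_c$.

(c) An element of $\cc_R$ has constant trace along all the deformations $\pi_v$ if and only if it lies in $\cc^{\rm can}=\bigoplus_\co \CC\, C_\co$.
\end{thm}

Thus $\tr(T_w,\pi_c)$ is obtained by expanding $T_w$ in the canonical basis and evaluating a character of $\tW$. For equal parameters, tempered characters can be extracted from the geometry of \cite{KL2}. For classical types there is an inductive algorithm of Ciubotaru, Kato and Kato \cite{CKK}, based on the exotic nilpotent cone. Theorem \ref{main} treats all types and all weight functions in the same way, and it uses no geometry of the dual group.

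\

For a real group, Harish-Chandra \cite{HC} recovers a discrete series character from its values on a compact Cartan subgroup, by means of matching conditions and a growth condition. The next theorem is an analogue for affine Hecke algebras, with the bar involution in place of the matching conditions. A class $\co$ is {\it elliptic} if $d(\co)=0$.

\begin{thm}\label{discrete}
Assume that the root datum is semisimple. Let $\pi_c$ be a simple tempered $H_c$-module and $\chi$ the character of $\pi_1$.

(a) $\pi_c$ is a discrete series if and only if $\tr(C_\co(c),\pi_c)=0$ for every class $\co$ of elements of infinite order.

(b) Assume that $\pi_c$ is a discrete series, and let $w \in \tW$ be non-elliptic. Choose $\l \in |W|X$, fixed by the linear part of $w$, such that $t^\l w$ has infinite order. If $\co$ is the class of $t^\l w$, then
$$\chi(w)=-\sum_{\co' \prec \co} p_{\co',\co}(1)\,\chi(\co').$$
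\end{thm}

By Theorem \ref{basis}, formula (b) lowers $d$ at each step. So it computes $\chi$ from its elliptic values, and Theorem \ref{main} then gives the whole character of $\pi_c$. The discrete series were classified in \cite{OS}, and they are parametrized through their elliptic characters in \cite{CO}.

\

Finally, let $L=1$. Let $b_w$ be the Kazhdan-Lusztig basis, normalized by $b_s=T_s+v\i$. Let $\cj=\bigoplus_z \CC\, t_z$ be Lusztig's asymptotic algebra and $\phi: H \to A \otimes \cj$ his homomorphism. We write $\phi(b_w)=\sum_z g_{w,z}t_z$, where $g_{w,z} \in \NN[v,v\i]$.

\begin{thm}\label{KL}
(a) For $z \in \tW$ there is a unique $\mathbf t_z \in \cc^{\rm can}$ such that $\tr(\mathbf t_z,\phi^*N)=\tr(t_z,N)$ for all finite-dimensional $\cj$-modules $N$. These elements span $\cc^{\rm can}$, and $b_w=\sum_z g_{w,z}\mathbf t_z$ in $\cc_R$. For $GL_n$, the distinct nonzero $\mathbf t_z$ form a basis.

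(b) Assume that $X$ is the cocharacter lattice of a group with connected center. Let $\mu$ be dominant, $V_\mu$ the corresponding simple module of the dual group, and $n_\mu$ the longest element of $Wt^\mu W$. Then
$$b_{n_\mu}=\Big(\sum_{y \in W}v^{2\ell(y)-\ell(w_0)}\Big)\sum_{\l \text{ dominant}} \dim V_\mu(\l)\; C_\l \quad \text{ in } \cc_R.$$
Here $C_\l$ is the average of the $C_\co$ attached to the elements $t^\l u$, where $u$ runs over the stabilizer of $\l$ in $W$.
\end{thm}

That $\phi$ induces an isomorphism of cocenters is known \cite{BDD}. What (a) adds is that the cocenter of $\cj$ is found inside that of $H$ by the recursion of Theorem \ref{basis}. The weight multiplicities in (b) are the ones which count orbits of components of affine Deligne-Lusztig varieties for unramified classes \cite{XZ}.

\

These results have limits. The recursion does not decide which representations of $\tW$ are limits of {\it simple} tempered modules. The polynomials $p_{\co',\co}$ can have negative coefficients, and we give no sheaf-theoretic construction of $C_\co$. We also prove nothing new about the nonemptiness or dimension of affine Deligne-Lusztig varieties.

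The proofs rest on the identity $T_x^n=T_{x^n}$ for fundamental $x$. It makes the bar involution triangular with respect to Newton points. It also shows that the trace of $E_\co$ on a tempered deformation involves only nonpositive powers of $v$. From Solleveld's theorem we deduce that tempered characters commute with the bar involution. The trace of $C_\co$ is then symmetric under $v \mapsto v\i$ and has no positive powers, so it is constant.

\section{Preliminaries}
\subsection{}\label{weyl} The group $\tW$ acts on $V=X \otimes \RR$, which carries a $W$-invariant inner product $(\,,)$. By a hyperplane we mean an affine root hyperplane. Let $\D$ be the alcove in the dominant chamber with $0 \in \bar\D$. Then $\tW=W^a \rtimes \Omega$, where $\Omega$ is the stabilizer of $\D$, and $\ell(w)$ counts the hyperplanes between $\D$ and $w\D$. Put $S=S^a \cap W$. Let $w_0$ be the longest element of $W$ and $2\rho$ the sum of the positive roots.

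For $w \in \tW$ let $\dot w \in W$ be its linear part. Define $\nu_w \in V$ by $w^n=t^{n\nu_w}$ for sufficiently divisible $n$. Then $\dot w\nu_w=\nu_w$, and
$$V_w=\{p \in V;\ w(p)=p+\nu_w\}$$
is a nonempty affine subspace, stable under translation by $\RR\nu_w$. If $w \in \co$, the {\it Newton point} $\nu_\co$ is the dominant conjugate of $\nu_w$, and the {\it Kottwitz point} is the image of $w$ in the abelian group $\Omega$. Newton points are compared in the dominance order.

\begin{thm}[{\cite{HN}, \cite[Theorem 1.2]{CH}}]\label{min}
(a) Every $w \in \co$ can be moved to an element $w'$ of minimal length in $\co$ by successive conjugations by simple reflections, none of which increases the length. One can choose $w'$ and a point $p \in \bar\D \cap V_{w'}$ such that every hyperplane through $p$ contains $V_{w'}$.

(b) The image $T_\co \in \cc$ of $T_w$, for $w$ of minimal length in $\co$, depends only on $\co$. The $T_\co$ form an $A$-basis of $\cc$.
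\end{thm}

The coefficients of $T_w$ in this basis are the {\it class polynomials}.

\begin{lem}\label{support}
In $\cc$, the element $T_w$ is a combination of those $T_\co$ for which $\co$ contains an element $\le w$.
\end{lem}
\begin{proof}
Suppose that $\ell(sws)=\ell(w)$ and $sws \neq w$. Then $\{w,sws\}=\{sy,ys\}$ with $\ell(y)=\ell(w)-1$. The elements below $sy$ are the $y'$ and $sy'$ with $y' \le y$, and those below $ys$ are the $y'$ and $y's$. So passing from $w$ to $sws$ changes neither the image of $T_w$ nor the set of classes in the statement. If $\ell(sws)<\ell(w)$, then $T_w=(v^{L(s)}-v^{-L(s)})T_{sw}+T_{sws}$ in $\cc$, and both $sw$ and $sws$ are below $w$. Now use Theorem \ref{min} and induction on $\ell(w)$.
\end{proof}

\subsection{}\label{bernstein} Let $\theta_\l$ $(\l \in X)$ be the Bernstein elements, with $\theta_\l=T_{t^\l}$ for dominant $\l$; see \cite{L4}. For $I \subset S$, the $\theta_\l$ and the $T_s$ with $s \in I$ generate the affine Hecke algebra $\tH_I$ of $\tW_I=X \rtimes W_I$. For dominant $\nu$, let $I(\nu)$ be the set of $s \in S$ which fix $\nu$. We need four standard facts.

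(B1) For $y \in W$, the element $T_{t^\l}$ is conjugated to $T_{t^{y\l}}$ by a product of elements $T_s^{\pm 1}$ which specializes to $y$ at $v=1$. Also $\overline{\theta_\l}=T_{w_0}\theta_{w_0\l}T_{w_0}\i$.

(B2) For dominant $\l$, the centralizer of $\theta_\l$ is $\tH_{I(\l)}$. This is seen by comparing leading terms in the basis $T_y\theta_\mu$.

(B3) Let $\s$ be an $\tH_I$-module. The eigenvalues of $\theta_\l$ on $\Ind_I\s=H \otimes_{\tH_I}\s$ are those of the $\theta_{y\i\l}$ on $\s$, where $y$ runs over the minimal representatives of $W/W_I$. If $\l$ is dominant, then each $y\i\l$ is dominant for $I$.

(B4) In the Grothendieck group, the restriction of $\Ind_I\s$ to $\tH_K$ is a sum over the minimal representatives $y$ of $W_K \backslash W/W_I$. The term for $y$ is obtained by restricting $\s$ to $\tH_{I \cap y\i Ky}$, transporting it by $y$, and inducing to $\tH_K$; see \cite[Lemma 4.2]{CH}.

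\subsection{}\label{families} All modules are finite-dimensional. An $H_c$-module is {\it tempered} if the eigenvalues of $\theta_\l$ have absolute value $\le 1$ for all dominant $\l$. For a semisimple root datum, a simple module is a {\it discrete series} if these inequalities are strict whenever $\l \neq 0$.

A {\it family} $\pi$ is a vector space with $H_v$-module structures $\pi_v$ for $c\i \le v \le c$, such that each $\pi_v(T_w)$ is real analytic in $v$. It is {\it monomial} if, for every $\l$, the eigenvalues of $\pi_v(\theta_\l)$, counted with multiplicity, are $\zeta_jv^{a_j}$ with constants $\zeta_j \in \CC^\times$ and $a_j \in \RR$. It is {\it tempered} if moreover $|\zeta_j|=1$ and $a_j \le 0$ for dominant $\l$. By (B3), both properties are preserved by induction.

\begin{thm}[{\cite[Introduction, Theorems 4, 5 and Corollary 6]{So}}]\label{deform}
(a) Every simple tempered $H_c$-module is the member $\pi_c$ of a tempered family $\pi$ such that the weights of $X$ on $\pi_1$ lie in one $W$-orbit.

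(b) The characters of these $\pi_1$ form a basis of the span of the characters of the unitary representations of $\tW$.
\end{thm}

In \cite{So}, part (a) appears in the following form. If $\pi_c$ has central character $Wt$, then $\pi_v$ is analytic in $v=c^\varepsilon$ for $-1 \le \varepsilon \le 1$ and has central character $W(t|t|^{\varepsilon-1})$. At each $v$, the characteristic polynomial of $\theta_\l$ is therefore one of finitely many analytic candidates. Hence it is the same candidate for all $v$, and the family is tempered in our sense.

\begin{lem}\label{separate}
Every function on a finite set of conjugacy classes of $\tW$ extends to a linear combination of the characters of the $\pi_1$ in Theorem \ref{deform}.
\end{lem}
\begin{proof}
Let $y,y' \in W$. Then $t^\l y$ and $t^{\l'}y'$ are conjugate if and only if some $u \in W$ satisfies $uyu\i=y'$ and $u\l-\l' \in (1-y')X$. Finitely generated abelian groups are residually finite. So the given classes stay distinct in some finite quotient $\tW/nX$. Apply Theorem \ref{deform} (b) to the characters of this quotient.
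\end{proof}

For a family $\pi$, define the family $\pi^\dagger$ by $\pi^\dagger_v(h)=\pi_{1/v}(\bar h)$. Then $\pi^\dagger_1=\pi_1$. If $\theta_{-w_0\l}$ has eigenvalues $\zeta_jv^{a_j}$ on $\pi$, then by (B1) the element $\theta_\l$ has eigenvalues $\zeta_j\i v^{a_j}$ on $\pi^\dagger$. So $\pi^\dagger$ is monomial, or tempered, whenever $\pi$ is.

\subsection{}\label{finite} Let $J \subset S^a$ generate a finite group $W_J$, with Hecke algebra $H_J \subset H$. Let $x \in \tW$ be of minimal length in $W_Jx$, with $xJx\i=J$. Conjugation by $x$ is an automorphism $\d$ of $(W_J,J)$, and $T_xh=\d(h)T_x$ for $h \in H_J$. Choose $n$ with $\d^n=1$. Form $\hat W=W_J \rtimes \ZZ/n$ and $\hat H=H_J \rtimes \ZZ/n$, and write $\d$ also for the generator of $\ZZ/n$.

The algebra $\CC(v) \otimes \hat H$ is split semisimple. For $H_J$ this is \cite[Theorem 9.3.5]{GP}. By Clifford theory it remains to find intertwiners of finite order for the simple modules fixed by a power of $\d$, and this reduces to the case where $W_J$ is irreducible. As $\d$ preserves root lengths, it is then trivial or $W_J$ is simply laced. In the latter case Lusztig's isomorphism with the group algebra \cite{L1}, which commutes with diagram automorphisms, supplies the intertwiner.

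The specialization of $\hat H$ at any $v>0$ is semisimple. By Tits' deformation theorem, each irreducible character $\psi$ of $\hat W$ lifts to an irreducible character $\psi_v: \hat H \to A$. At every $v>0$ the $\psi_v$ specialize to the irreducible characters, and their central idempotents $e_\psi$ lie in $R \otimes \hat H$; see \cite[Chapter 7]{GP}. The lifting commutes with restriction to $\d$-stable subsets of $J$. The bar involution permutes the $e_\psi$ and is trivial at $v=1$, so it fixes them.

For $u \in W_J$ define $h_u \in R \otimes H_J$ by
$$h_u\d=\sum_\psi \frac{\psi(u\d)}{\psi(1)}\,e_\psi.$$
Twisting by characters of $\ZZ/n$ shows that the right side does lie in $(R \otimes H_J)\d$. The element $h_u$ does not depend on $n$, and
\begin{equation}\label{hu}
\overline{h_u}=h_u, \qquad \psi_v(h_u\d)=\psi(u\d) \ \text{ for all } \psi.
\end{equation}
At $v=1$, the element $h_u\d$ is the average of the $W_J$-conjugates of $u\d$.

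Two elements of $\CC(v) \otimes H_J\d$ with the same character values differ by a sum of commutators $[h,h'\d]$ with $h,h' \in \CC(v) \otimes H_J$. So under $h\d \mapsto hT_x$ they have the same image in $\CC(v) \otimes \cc$. In particular, orthogonality of characters gives
\begin{equation}\label{Tu}
T_uT_x=\sum_{u' \in W_J} a_{u,u'}\,h_{u'}T_x \ \text{ in } \cc_R, \qquad a_{u,u'}=\frac{1}{|\hat W|}\sum_\psi \psi_v(T_u\d)\,\psi((u'\d)\i) \in A.
\end{equation}

\section{The standard basis}\label{standard}
In this section we construct the elements $E_\co$ and compute their traces on families. We call a point $p \in V_w$ {\it good} if every hyperplane through $p$ is parallel to $\nu_w$. The good points are open and dense in $V_w$, and the point in Theorem \ref{min} (a) is good. The following lemma is a version of the decomposition in \cite{HN}.

\begin{lem}\label{good}
Let $p \in \bar\D \cap V_w$ be good, and let $J$ be the set of $s \in S^a$ fixing $p$. Then $w=ux$, where $u \in W_J$ and $x$ is fundamental, of minimal length in $W_Jx$, with $xJx\i=J$. For every $w' \in W_Jx$ we have $\nu_{w'}=\nu_w$, and $p$ is a good point of $V_{w'}$.
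\end{lem}
\begin{proof}
Put $\nu=\nu_w$. The points $w^k(p)=p+k\nu$ are all good, so they lie on the same hyperplanes, namely those of $W_J$. Hence $w$ normalizes $W_J$. Let $D$ be the chamber for $W_J$ which contains $\D$. There is a unique $x \in W_Jw$ with $xD=D$. It permutes the walls of $D$, and none of these separates $\D$ from $x\D$. So $xJx\i=J$, and $x$ is minimal in $W_Jx$.

Each $w' \in W_Jx$ sends $p$ to $p+\nu$, and its linear part fixes $\nu$. This gives the last assertion. The hyperplanes between $\D$ and $x^k\D$ are those which cross the segment $[p,p+k\nu]$ transversally. Their number is $k\ell(x)$, so $x$ is fundamental.
\end{proof}

Let $p \in V_w$ be any good point. Choose $y \in \tW$ with $y\i p \in \bar\D$, and write $y\i wy=ux$ as in Lemma \ref{good}. Let $E(w,p) \in \cc_R$ be the class of $h_uT_x$. Any other choice of $y$ has the form $yu_1\omega$ with $u_1 \in W_J$ and $\omega \in \Omega$. The factor $u_1$ does not change $h_uT_x$, and $\omega$ conjugates it by $T_\omega$. So $E(w,p)$ is well defined.

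\begin{prop}\label{welldefined}
$E(w,p)$ depends only on the conjugacy class $\co$ of $w$.
\end{prop}
\begin{proof}
It is enough to prove independence of $p$. Let $p$ be good. After conjugating, we may assume $p \in \bar\D$, and we use the notation of Lemma \ref{good}.

Step 1. Let $p' \in V_w$ be close to $p$. Then $p'$ is good, and an alcove whose closure contains $p'$ also has $p$ in its closure. So we may assume $p' \in \bar\D$. Let $J' \subset J$ and $x'$ be attached to $p'$. A hyperplane through $p$ which misses $p'$ is parallel to $\nu$, so it has $p'$ and $p'+\nu$ on the same side. Hence $x'D=D$, that is, $x'=x$. The lifting of characters commutes with restriction from $J$ to $J'$. By \eqref{hu} we get $E(w,p')=E(w,p)$.

Step 2. Let $p'=p+r\nu$ be good, where $0<r<1$. The same hyperplanes pass through $p$ and $p'$. Let $a\D$, with $a \in W^a$, be the alcove in $D$ whose closure contains $p'$, and write $x=ab$. The data attached to $a\i wa$ and $a\i p'$ are $a\i Ja$, $a\i ua$ and $a\i xa=ba$. Counting the hyperplanes crossed by the segments between $p$, $p'$, $p+\nu$ and $p'+\nu$, we find $\ell(ab)=\ell(a)+\ell(b)=\ell(ba)$. So $T_{ba}=T_a\i T_xT_a$. As $a$ is minimal in $W_Ja$, we also have $T_a\i T_sT_a=T_{a\i sa}$ for $s \in J$. Therefore $E(w,p')=E(w,p)$.

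Now let $p_0 \in V_w$ be arbitrary, and choose $0<r<1$ with $p_0+r\nu$ good. By the two steps, $E(w,p)=E(w,p+r\nu)=E(w,p_0+r\nu)$ for all good $p$ near $p_0$. So $E(w,\cdot)$ extends to a locally constant function on the connected space $V_w$.
\end{proof}

We denote this element by $E_\co$ or $E_w$. At $v=1$ it is the class of $w$.

\begin{prop}\label{Ebasis}
The $E_\co$ form an $R$-basis of $\cc_R$. Each $T_\co$ is an $A$-linear combination of those $E_{\co'}$ for which $\co'$ has the same Newton and Kottwitz points as $\co$.
\end{prop}
\begin{proof}
The second statement follows from Theorem \ref{min} (a), Lemma \ref{good} and \eqref{Tu}. Each class $\co$ has a representative $ux$ of length at most $\<2\rho,\nu_\co\>+\ell(w_0)$. So only finitely many classes have a given Kottwitz point and a bounded Newton point. A dimension count for each pair of invariants gives the first statement.
\end{proof}

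The next lemma is a form of Casselman's theorem on characters and Jacquet modules \cite{Ca}.

\begin{lem}\label{key}
Let $w \in \tW$ with $\nu=\nu_w$ dominant, and put $K=I(\nu)$. Then $E_w$ has a representative $e \in R \otimes \tH_K$ with the following property. If $\tau$ is a family of $\tH_K$-modules on which some $\theta_{n\nu}$, with $n \ge 1$, acts by a scalar $\zeta v^{na}$, then
$$\tr(e,\tau_v)=v^a\tr(w,\tau_1).$$
\end{lem}
\begin{proof}
Choose a conjugate $ux$ of $w$ as in Lemma \ref{good}. Replacing $n$ by a multiple, we may assume that $\d^n=1$ and that $x^n$ is a translation. Since $x$ is fundamental, $T_x^n=T_{x^n}$. By (B1) there is a unit $g$, specializing to some $y \in W$, with $gT_x^ng\i=\theta_{n\nu}$. By (B2), conjugation by $g$ carries $H_J$ and $T_x$ into $\tH_K$. Put $e=gh_uT_xg\i$.

The element $yuxy\i$ is conjugate to $w$ by an element whose linear part fixes $\nu$, hence by an element of $\tW_K$. Also $yW_Jy\i \subset \tW_K$. So the formula holds at $v=1$.

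Choose $\eta$ with $\eta^n=\zeta$. Let $H_J$ act on $\tau_v$ through conjugation by $g$, and let $\d$ act by $\eta\i v^{-a}gT_xg\i$. This makes $\tau_v$ a module over the specialization of $\hat H$ at $v$. By \eqref{hu}, the number $\eta\i v^{-a}\tr(e,\tau_v)$ is a sum of at most $\dim\tau$ values $\psi(u\d)$. So it is a continuous function of $v$ with values in a finite set, and it is constant.
\end{proof}

Let $\pi$ be a monomial family, and keep the notation of the lemma. The analytic functions on $[c\i,c]$ form a principal ideal domain. Over this ring, the kernel of $\theta_{n\nu}-\zeta v^{na}$ is a saturated $\tH_K$-submodule. So the restriction of $\pi$ to $\tH_K$ has a filtration by subfamilies, with quotients $\tau_i$ on which $\theta_{n\nu}$ acts by scalars $\zeta_iv^{na_i}$. Hence
\begin{equation}\label{trace}
\tr(E_w,\pi_v)=\sum_i v^{a_i}\tr(w,\tau_{i,1}).
\end{equation}
Let $\pi_c^{x,a}$ be the sum of the generalized eigenspaces of $T_x$ on $\pi_c$ for the eigenvalues of absolute value $c^a$. It is stable under $H_J$ and $T_x$. Collecting the terms of \eqref{trace} with equal exponents, we obtain
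\begin{equation}\label{trace2}
\tr(E_w,\pi_v)=\sum_a (v/c)^a\tr(h_uT_x,\pi_c^{x,a}).
\end{equation}
If $\pi$ is tempered, then all exponents are $\le 0$. If in addition $\nu$ is fixed by $W$, then $-\nu$ is dominant as well, and all exponents are $0$.

In the standard basis, induced characters are given by the classical formula of Frobenius; compare \cite{vD}. Write $E^I_z$ for the standard basis attached to $\tH_I$.

\begin{prop}\label{frobenius}
Let $\s$ be a monomial family of $\tH_I$-modules. Then
$$\tr(E_w,\Ind_I\s_v)=\sum_{g \in \tW/\tW_I,\ g\i wg \in \tW_I}\tr(E^I_{g\i wg},\s_v).$$
\end{prop}
\begin{proof}
We may assume that $\nu=\nu_w$ is dominant. Put $K=I(\nu)$. For $y$ as in (B4), the vector $y\i\nu$ is dominant for $I$, and $I_y=I \cap y\i Ky$ is the set of $s \in I$ which fix it. Filter the restriction of $\s$ to $\tH_{I_y}$ as above, with quotients $\tau_{y,i}$ on which $\theta_{ny\i\nu}$ acts by $\zeta_{y,i}v^{na_{y,i}}$. After transport by $y$ and induction to $\tH_K$, the central element $\theta_{n\nu}$ acts by the same scalar. By (B4), Lemma \ref{key} and the formula for induced characters of groups,
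$$\tr(E_w,\Ind_I\s_v)=\sum_y\sum_m\sum_i v^{a_{y,i}}\tr\big((my)\i w(my),\tau_{y,i,1}\big).$$
Here $m$ runs over the cosets in $\tW_K/y\tW_{I_y}y\i$ with $(my)\i w(my) \in \tW_{I_y}$. This condition is equivalent to $(my)\i w(my) \in \tW_I$. So the products $g=my$ run over the index set in the statement. By \eqref{trace} for $\tH_I$, the inner sum is $\tr(E^I_{g\i wg},\s_v)$.
\end{proof}

\section{Proof of Theorems \ref{basis} and \ref{main}}

\begin{lem}\label{triangular}
We have $\overline{E_\co} \in E_\co+\sum_{\co' \prec \co}R\,E_{\co'}$.
\end{lem}
\begin{proof}
Represent $E_\co$ by $h_uT_x$. Let $w_J$ be the longest element of $W_J$, and put
$$B=\{z \in \tW;\ z \le xw_J\} \setminus xW_J.$$
As $xw_J=w_Jx$ is the longest element of $W_JxW_J$, the set $B$ is stable under left and right multiplication by $W_J$. It consists of the $z$ for which the minimal element of $zW_J$ is $<x$. In particular it is a lower set for the Bruhat order.

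We have $\overline{h_u}=h_u$ and $\overline{T_x} \in T_x+\sum_{y<x}A\,T_y$. So $\overline{h_uT_x}-h_uT_x$ is an $R$-linear combination of the $T_z$ with $z \in B$. All elements of $B$ have the Kottwitz point of $x$. By Lemma \ref{support} and Proposition \ref{Ebasis}, it remains to show that every $z \in B$ has Newton point $<\nu_\co$.

Write $z=y_1u_1$, then $u_1z=y_2u_2$, and so on, with $y_k<x$ and $u_k \in W_J$. This gives $z^n=y_1 \cdots y_nu_n$. Since $x$ is fundamental, $y_1 \cdots y_n \le x^n$. For sufficiently divisible $n$ we have $x^n=t^{n\nu_x}$, so $y_1 \cdots y_n(0)$ lies in the convex hull of $W(n\nu_x)$. Dividing by $n$ and passing to the limit, we see that $\nu_z$ lies in the convex hull of $W\nu_x$. So the Newton point of $z$ is $\le \nu_\co$. It differs from $\nu_\co$, because $\ell(z^n) \le n(\ell(x)-1)+\ell(w_J)$.
\end{proof}

The denominators of $h_u$ could obstruct the Kazhdan-Lusztig recursion. We show that they cancel.

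\begin{prop}\label{integral}
We have $\overline{E_\co} \in E_\co+\sum_{\co' \prec \co}A\,E_{\co'}$.
\end{prop}
\begin{proof}
Call a function on $[c\i,c]$ {\it elementary} if it is a linear combination of real powers of $v$. Such a function is entire in $\log v$. So an elementary rational function has no pole in $\CC^\times$, and it lies in $A$.

Write $\overline{E_\co}=\sum r_{\co'}E_{\co'}$, and suppose that the set $\Sigma$ of classes for which $r_{\co'}$ is not elementary is nonempty. Let $\pi$ be a monomial family. By \eqref{trace}, the functions $\tr(E_{\co'},\pi_v)$ and $\tr(\overline{E_\co},\pi_v)=\tr(E_\co,\pi^\dagger_{1/v})$ are elementary. Hence so is
$$F_\pi(v)=\sum_{\co' \in \Sigma}r_{\co'}(v)\tr(E_{\co'},\pi_v).$$

Let $\nu$ have the largest norm among the Newton points of the classes in $\Sigma$, and put $I=I(\nu)$. Let $\s$ be a tempered family for $\tH_I$. For $\xi \in \RR$, the map $z \mapsto \exp(\sqrt{-1}\,\xi(\nu_z,\nu))$ is a character of $\tW_I$ which is trivial on all reflections. Twist $\s$ by it, and let $\pi$ be the induced family. By Proposition \ref{frobenius},
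$$F_\pi(v)=\sum_b \exp(\sqrt{-1}\,\xi b)\,F_b(v),$$
where the sum is finite and $F_b$ collects the terms $z=g\i wg$ with $(\nu_z,\nu)=b$. Since $F_\pi$ is elementary for every $\xi$, each $F_b$ is elementary.

By the choice of $\nu$, the equality $(\nu_z,\nu)=(\nu,\nu)$ forces $\nu_z=\nu$. For each $\co' \in \Sigma$ with Newton point $\nu$, choose $w_{\co'} \in \co'$ with $\nu_{w_{\co'}}=\nu$. Only the trivial coset contributes to $F_{(\nu,\nu)}$. As $\nu$ is fixed by $W_I$, the trace of $E^I_{w_{\co'}}$ on $\s_v$ is constant. Thus
$$F_{(\nu,\nu)}(v)=\sum_{\co' \in \Sigma,\ \nu_{\co'}=\nu} r_{\co'}(v)\tr(w_{\co'},\s_1).$$
By Lemma \ref{separate} for $\tW_I$, each $r_{\co'}$ in this sum is elementary. This is a contradiction.
\end{proof}

\begin{prop}\label{selfdual}
If $\pi$ is a tempered family, then $\tr(\bar h,\pi_v)=\tr(h,\pi_{1/v})$ for all $h \in \cc_R$.
\end{prop}
\begin{proof}
Write $[\pi_c]=\sum_k m_k[\pi^k_c]$ in the Grothendieck group, where the $\pi^k$ are distinct families from Theorem \ref{deform}. The right side of \eqref{trace2} is additive in $\pi_c$. So $\pi_v$ and $\sum_k m_k\pi^k_v$ have the same character for every $v$. By Theorem \ref{deform} (b), the $m_k$ are determined by the character of $\pi_1$.

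Thus two tempered families with the same character at $v=1$ have the same character everywhere. Apply this to $\pi$ and $\pi^\dagger$.
\end{proof}

Only finitely many classes are $\prec \co$. So Proposition \ref{integral} and the argument of \cite{KL1} give the existence and uniqueness of $C_\co$. Explicitly, suppose that the $C_{\co'}$ with $\co' \prec \co$ are known, and write $\overline{E_\co}-E_\co=\sum q_{\co'}C_{\co'}$ with $q_{\co'} \in A$. Then $\overline{q_{\co'}}=-q_{\co'}$, and we must take
$$C_\co=E_\co+\sum_{\co' \prec \co} q^-_{\co'}\,C_{\co'},$$
where $q^-$ is the part of $q$ of negative degree. The last assertion of Theorem \ref{basis} will be deduced from Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi$ be any tempered family, and put $f(v)=\tr(C_\co,\pi_v)$. By \eqref{trace}, $f$ is a combination of powers $v^a$ with $a \le 0$. By Proposition \ref{selfdual}, $f(v)=f(v\i)$. So $f$ is constant, which proves (a). The terms $p_{\co',\co}E_{\co'}$ contribute only negative powers. Hence \eqref{trace2} also gives
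\begin{equation}\label{weak}
\tr(C_\co,\pi_v)=\tr(h_uT_x,\pi_c^{x,0}).
\end{equation}

Part (b) follows from (a) and Theorem \ref{deform} (b).

For (c), suppose that $\sum f_\co C_\co$ has constant traces. Then $\sum(f_\co(v)-f_\co(1))\,C_\co(1)$ has trace $0$ on every $\pi_1$. The $C_\co(1)$ form a basis of the cocenter of $\CC[\tW]$. By Lemma \ref{separate}, every $f_\co$ is constant.
\end{proof}

\begin{rmk}
The proof applies to $\Ind_I(\s \otimes \omega)$, where $\s$ is a tempered family and $\omega$ is a unitary character of $\tW_I$ trivial on all reflections. Both sides of (a) are regular functions of $\omega$. So (a) holds for non-unitary $\omega$ too, and hence for all standard modules of the Langlands classification.
\end{rmk}

\begin{proof}[End of the proof of Theorem \ref{basis}]
For $I \subset S$ let $d(I)$ be the dimension of $V^{W_I}$. Let $\s$ be a tempered family for $\tH_I$, and put $\pi=\Ind_I\s$. If $z \in \co' \cap \tW_I$, then $d(\co') \ge d(I)$, and equality forces $\nu_z$ to be fixed by $W_I$. By Proposition \ref{frobenius}, $\tr(E_{\co'},\pi_v)$ is therefore zero if $d(\co')<d(I)$, and constant if $d(\co')=d(I)$.

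Among the classes with $p_{\co',\co} \neq 0$, let $\co_0$ have the largest $d$. Suppose that $d(\co_0) \ge d(\co)$. The pointwise stabilizer in $W$ of a subspace of $V$ is a parabolic subgroup. So there is $I$ with $d(I)=d(\co_0)$ such that $\co_0$ meets $\tW_I$.

For $\pi$ as above, $\tr(C_\co-E_\co,\pi_v)$ is constant and involves only negative powers of $v$. So it is zero, that is,
$$\sum_{\co' \prec \co} p_{\co',\co}(v)\tr(\co',\pi_1)=0.$$
Each $\co'$ meets $\tW_I$ in finitely many classes. By Lemma \ref{separate} for $\tW_I$, we may replace the character of $\s_1$ by the characteristic function of one class in $\co_0 \cap \tW_I$. This gives $p_{\co_0,\co}=0$, a contradiction.
\end{proof}

\section{Discrete series}

\begin{proof}[Proof of Theorem \ref{discrete}]
(a) Suppose that $\pi_c$ is a discrete series and that $\nu_\co \neq 0$. A power of $T_x$ is conjugate to $\theta_{n\nu_\co}$, so $\pi_c^{x,0}=0$. By \eqref{weak}, the trace of $C_\co$ vanishes.

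Suppose instead that for some dominant $\l \neq 0$ the operator $\theta_\l$ has eigenvalues $\xi_1,\dots,\xi_r$ of absolute value $1$, with $r \ge 1$. Let $\co$ be the class of $t^{k\l}$. Taking a good point inside $\D$, we get $E_\co=\theta_\l^k$. By \eqref{weak}, the trace of $C_\co$ is $\sum_j\xi_j^k$. This is nonzero for some $k \ge 1$.

(b) By (a) and Theorem \ref{main}, every class $\co$ of elements of infinite order satisfies
\begin{equation}\label{recursion}
\chi(\co)=-\sum_{\co' \prec \co}p_{\co',\co}(1)\,\chi(\co').
\end{equation}
It remains to show that $\chi$ factors through $\tW/|W|X$.

Among the elements $z$ with $\chi(z) \neq 0$, choose one whose class has the smallest $d$. We claim that $z$ is elliptic. Otherwise $\dot z$ fixes some nonzero $\mu \in X$. For large $k$, the element $t^{k\mu}z$ has infinite order and the same $d$ as $z$. By \eqref{recursion} and Theorem \ref{basis}, $\chi(t^{k\mu}z)=0$. Since $\pi_1(t^\mu)$ is invertible, the identity is a linear combination of its large powers. So $\chi(z)=0$, and the claim follows.

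As $\chi(z) \neq 0$, the element $\dot z$ fixes some weight $t: X \to \CC^\times$ of $\pi_1$. Since $z$ is elliptic, $\sum_{k=1}^{|W|}\dot z^k=0$ on $X$. Hence $t^{|W|}=1$. All weights of $\pi_1$ are conjugate to $t$, so $|W|X$ acts trivially on every composition factor of $\pi_1$.
\end{proof}

\section{The Kazhdan-Lusztig basis}
In this section $L=1$. We use the following results of Lusztig \cite{L3}, where $a: \tW \to \{0,\dots,\ell(w_0)\}$ is his $a$-function.

(J1) The $g_{w,z}$ are bar-invariant, and they vanish if $a(z)<a(w)$. If $a(z)=a(w)$, then the coefficient of $v^{a(w)}$ in $g_{w,z}$ is $1$ for $z=w$ and $0$ otherwise.

(J2) The coefficients of $\phi(T_w)$ have degree at most $\ell(w_0)$. This follows from the same bound for the structure constants of the basis $T_w$.

(J3) At $v=1$, the modules $\phi^*N$ span the Grothendieck group of $\tW$.

\begin{proof}[Proof of Theorem \ref{KL}]
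(a) Let $N$ be a $\cj$-module and $x$ a fundamental element. By (J2), the matrices of the powers $T_x^k=T_{x^k}$ on $\phi^*N$ have entries in $A$ of bounded degree. So the eigenvalues of $T_x$ are integral over $\CC[v\i]$.

Extend scalars to an algebraic closure of $\CC(v)$, and take a simple subquotient for the algebra generated by $H_J$ and $T_x$. On it, $h_uT_x$ has trace $\eta\,\psi(u\d)$, where $\eta^n$ is an eigenvalue of $T_x^n$. It follows that the rational function $\tr(E_\co,\phi^*N)$ lies in $\CC[v\i]$, and hence so does $\tr(C_\co,\phi^*N)$. By (J1), $\phi$ commutes with the bar involution. So $\tr(C_\co,\phi^*N)$ is constant. By (J3) and Lemma \ref{separate}, an element of $\cc^{\rm can}$ is determined by these traces.

By Proposition \ref{Ebasis}, we can write $b_w=\sum_k v^k\beta_{w,k}$ with $\beta_{w,k} \in \cc^{\rm can}$. Let $g_{w,z,k}$ be the coefficient of $v^k$ in $g_{w,z}$. Comparing coefficients gives
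$$\tr(\beta_{w,k},\phi^*N)=\sum_z g_{w,z,k}\tr(t_z,N).$$
Define, by descending induction on $a(w)$,
$$\mathbf t_w=\beta_{w,a(w)}-\sum_{a(z)>a(w)}g_{w,z,a(w)}\,\mathbf t_z.$$
By (J1), $\mathbf t_w$ has the required traces. Hence $\beta_{w,k}=\sum_z g_{w,z,k}\mathbf t_z$, which is the expansion of $b_w$. Since the $b_w$ span $\cc_R$, the $\mathbf t_z$ span $\cc^{\rm can}$.

For $GL_n$, Xi \cite{Xi} identifies $\cj$ with a product of matrix algebras over representation rings of reductive groups. Each $t_z$ becomes a matrix whose only nonzero entry is an irreducible character. So the distinct nonzero functions $N \mapsto \tr(t_z,N)$ are linearly independent.

(b) For $I \subset S$ let $e_I \in R \otimes H_I$ be the idempotent of the character $T_s \mapsto v$. Let $z_\l=\sum_{\l' \in W\l}\theta_{\l'}$. By \cite[\S 8]{L2},
$$b_{n_\mu}=\Big(\sum_{y \in W}v^{2\ell(y)-\ell(w_0)}\Big)\sum_{\l \text{ dominant}}\dim V_\mu(\l)\,e_Sz_\l.$$
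So we must show that $e_Sz_\l=C_\l$. By Theorem \ref{main} and Lemma \ref{separate}, it suffices to compare their traces on each simple tempered $H_c$-module $\pi_c$, for every $c>1$.

Suppose first that $\pi_c$ has a unitary weight $t$. By the assumption on $X$ and Kato's criterion \cite{Ka}, $\Ind_\emptyset t$ is simple, and so it equals $\pi_c$. By Proposition \ref{frobenius} and \eqref{weak}, the trace of $C_\l$ is $\sum_{\l' \in W\l}t(\l')$. This is also the trace of $e_Sz_\l$.

Now suppose that $\pi_c$ has no unitary weight. A simple tempered module with a spherical vector has unitary weights \cite{Ma}, so $e_S\pi_c=0$. Put $I=I(\l)$ and $x=t^\l$. Using a small positive multiple of $\l$ as a good point, we find that the average of the $E_{t^\l u}$ over $u \in W_I$ is $e_I\theta_\l$. By \eqref{weak}, the trace of $C_\l$ is $\tr(e_I\theta_\l,\pi_c^{x,0})$. If $\l'$ is dominant for $I$, then $\l'+k\l$ is dominant for large $k$. So $\pi_c^{x,0}$ is a tempered $\tH_I$-module. It has no unitary weight, hence $e_I$ kills it. Both traces are zero.
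\end{proof}

\section{Examples}
\subsection{} Let $\tW=\<s_0,s_1\>$ be the infinite dihedral group, with $L(s_0)=a \le b=L(s_1)$. For a simple reflection $s$ we have
$$2T_s=(v^{L(s)}+v^{-L(s)})\,h_s+v^{L(s)}-v^{-L(s)}.$$
Multiplying out $T_{s_0}T_{s_1}$, we find for $a<b$ that
$$C_{s_0s_1}=T_{s_0s_1}+\tfrac12v^{-a-b}(E_{s_0}+E_{s_1})+\tfrac12v^{a-b}(E_{s_0}-E_{s_1}).$$
For $a=b$ the last term is absent. The correction terms correspond to the discrete series, on which $T_{s_0s_1}$ acts by $v^{-a-b}$ and by $-v^{a-b}$. So the recursion detects that the second one ceases to be a discrete series when $a=b$.

\subsection{} Let $\tW=\ZZ^n \rtimes S_n$ and $L=1$. A conjugacy class is a multiset $\mathbf x=\{(n_1,d_1),\dots,(n_k,d_k)\}$. Here the $n_i$ are the lengths of the cycles, and $d_i$ is the sum of the translation part over the $i$-th cycle.

For a set partition $\Pi$ of $\{1,\dots,k\}$, let $\mathbf x_\Pi$ be obtained by adding the vectors in each block. Let $m(\Pi)$ be the sum of $|n_id_j-n_jd_i|$ over the pairs $i<j$ which lie in a common block. Define $D_{\mathbf x}$ by the unitriangular system
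$$(-1)^{n-k}E_{\mathbf x}=\sum_\Pi v^{-m(\Pi)}D_{\mathbf x_\Pi}.$$

\begin{prop}
We have $(-1)^{n-k}C_{\mathbf x}=\sum_{m(\Pi)=0}D_{\mathbf x_\Pi}$.
\end{prop}
\begin{proof}
Let $\pi$ be induced from the Steinberg module of $GL_{m_1} \times \dots \times GL_{m_r}$, twisted by a unitary character $(z_1,\dots,z_r)$. By Proposition \ref{frobenius} and \eqref{trace},
$$(-1)^{n-k}\tr(E_{\mathbf x},\pi_v)=\sum_\Pi v^{-m(\Pi)}\varphi(\mathbf x_\Pi).$$
Here $\varphi(\mathbf x)=\sum_f\prod_i z_{f(i)}^{d_i}$, where $f$ runs over the bijections $\{1,\dots,k\} \to \{1,\dots,r\}$ with $m_{f(i)}=n_i$. So $\tr(D_{\mathbf x},\pi_v)=\varphi(\mathbf x)$. By \eqref{weak}, the difference of the two sides in the proposition has trace zero on every such $\pi$.

If this difference were nonzero, we could divide it by a power of $v-1$ so that it is nonzero at $v=1$. But the $\pi_1$ span the unitary characters of $\tW$, by Clifford theory and Young's rule. This contradicts Lemma \ref{separate}.
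\end{proof}

\begin{thebibliography}{GHKR}
\bibitem[BDD]{BDD}
R.~Bezrukavnikov, S.~Dawydiak and G.~Dobrovolska, \emph{On the structure of the affine asymptotic Hecke algebras}, with an appendix by R.~Bezrukavnikov, A.~Braverman and D.~Kazhdan, Transform. Groups \textbf{28} (2023).

\bibitem[Ca]{Ca}
W.~Casselman, \emph{Characters and Jacquet modules}, Math. Ann. \textbf{230} (1977), 101--105.

\bibitem[CH]{CH}
D.~Ciubotaru and X.~He, \emph{Cocenters and representations of affine Hecke algebras}, J. Eur. Math. Soc. \textbf{19} (2017), 3143--3177, arXiv:1409.0902.

\bibitem[CKK]{CKK}
D.~Ciubotaru, M.~Kato and S.~Kato, \emph{On characters and formal degrees of discrete series of affine Hecke algebras of classical types}, Invent. Math. \textbf{187} (2012), 589--635.

\bibitem[CO]{CO}
D.~Ciubotaru and E.~Opdam, \emph{A uniform classification of discrete series representations of affine Hecke algebras}, Algebra Number Theory \textbf{11} (2017), 1089--1134.

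\bibitem[GP]{GP}
M.~Geck and G.~Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori-Hecke algebras}, Oxford University Press, 2000.

\bibitem[GHKR]{GHKR}
U.~G\"ortz, T.~Haines, R.~Kottwitz and D.~Reuman, \emph{Affine Deligne-Lusztig varieties in affine flag varieties}, Compositio Math. \textbf{146} (2010), 1339--1382.

\bibitem[HC]{HC}
Harish-Chandra, \emph{Discrete series for semisimple Lie groups I}, Acta Math. \textbf{113} (1965), 241--318.

\bibitem[H]{H}
X.~He, \emph{Geometric and homological properties of affine Deligne-Lusztig varieties}, Ann. of Math. \textbf{179} (2014), 367--404.

\bibitem[HN]{HN}
X.~He and S.~Nie, \emph{Minimal length elements of extended affine Weyl groups}, Compositio Math. \textbf{150} (2014), 1903--1927.

\bibitem[Ka]{Ka}
S.-I.~Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo \textbf{28} (1981), 929--943.

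\bibitem[KL1]{KL1}
D.~Kazhdan and G.~Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent. Math. \textbf{53} (1979), 165--184.

\bibitem[KL2]{KL2}
D.~Kazhdan and G.~Lusztig, \emph{Proof of the Deligne-Langlands conjecture for Hecke algebras}, Invent. Math. \textbf{87} (1987), 153--215.

\bibitem[L1]{L1}
G.~Lusztig, \emph{On a theorem of Benson and Curtis}, J. Algebra \textbf{71} (1981), 490--498.

\bibitem[L2]{L2}
G.~Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque \textbf{101--102} (1983), 208--229.

\bibitem[L3]{L3}
G.~Lusztig, \emph{Cells in affine Weyl groups}, I, Adv. Stud. Pure Math. \textbf{6} (1985), 255--287; II, J. Algebra \textbf{109} (1987), 536--548; III, J. Fac. Sci. Univ. Tokyo \textbf{34} (1987), 223--243; IV, ibid. \textbf{36} (1989), 297--328.

\bibitem[L4]{L4}
G.~Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. \textbf{2} (1989), 599--635.

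\bibitem[Ma]{Ma}
I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem[N]{N}
S.~Nie, \emph{Fundamental elements of an affine Weyl group}, Math. Ann. \textbf{362} (2015), 485--499.

\bibitem[O]{O}
E.~Opdam, \emph{On the spectral decomposition of affine Hecke algebras}, J. Inst. Math. Jussieu \textbf{3} (2004), 531--648.

\bibitem[OS]{OS}
E.~Opdam and M.~Solleveld, \emph{Discrete series characters for affine Hecke algebras and their formal degrees}, Acta Math. \textbf{205} (2010), 105--187.

\bibitem[Sc]{Sc}
O.~Schiffmann, \emph{On the Hall algebra of an elliptic curve, II}, Duke Math. J. \textbf{161} (2012), 1711--1750.

\bibitem[So]{So}
M.~Solleveld, \emph{On the classification of irreducible representations of affine Hecke algebras with unequal parameters}, Represent. Theory \textbf{16} (2012), 1--87, arXiv:1008.0177.

\bibitem[vD]{vD}
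G.~van Dijk, \emph{Computation of certain induced characters of $p$-adic groups}, Math. Ann. \textbf{199} (1972), 229--240.

\bibitem[Xi]{Xi}
N.~Xi, \emph{The based ring of two-sided cells of affine Weyl groups of type $\tilde A_{n-1}$}, Mem. Amer. Math. Soc. \textbf{157} (2002), no.~749.

\bibitem[XZ]{XZ}
L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\end{thebibliography}
\end{document}
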